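# How quickly does a periodic dimer model relax under Glauber dynamics?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take any $\mathbb Z^2$-periodic bipartite planar graph with any positive periodic edge weights, and let its perfect matchings evolve by rotations around faces. Throughout the liquid phase, relaxation on scale $L$ is expected to take a time of order $L^2$. This has been established for a few lattices with uniform weights, through an exact cancellation that fails in general. We prove that, for every graph, all weights and every non-integer slope inside the Newton polygon, the relaxation time on the $L\times L$ torus lies between $cL^2$ and $CL^2\log^3L$. In a domain with almost-planar boundary heights, every initial surface becomes flat to within $O(\log^{3/2}L)$ in time $O(L^2\log^5L)$. If the boundary heights may themselves fluctuate by this amount, the same bound holds for the total-variation mixing time, whereas at a gaseous slope that mixing time is exponential in $L$. The main tool is a divergence-free flow on matchings with two nearby monomers, which exists on every periodic graph.

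## 1. Introduction

The equilibrium theory of dimers on periodic bipartite planar graphs is universal. Kenyon, Okounkov and Sheffield [KOS] attach to each weighted graph a Newton polygon $N$ of admissible slopes for the height function. At every non-integer slope in the interior $\mathring N$ the model is *liquid*: correlations decay polynomially and heights fluctuate like a Gaussian free field. The finitely many integer slopes of $\mathring N$ are, for generic weights, *gaseous*: correlations decay exponentially and the surface is rigid.

Far less is known about the Glauber dynamics, in which the dimers around a face are rotated at rate of order one. According to Spohn [S], the diffusively rescaled height should follow
$$\partial_\tau\phi=\mu(\nabla\phi)\sum_{i,j}\sigma_{ij}(\nabla\phi)\,\partial_i\partial_j\phi,$$
where $(\sigma_{ij})$ is the Hessian of the surface tension and $\mu$ is a mobility. This suggests a relaxation time of order $L^2$ in every liquid phase, that is, a dynamic exponent $z=2$ (see also Henley [H]).

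Laslier and Toninelli [LT1] proved a mixing time $L^{2+o(1)}$ for uniform matchings of the square, hexagonal and square-hexagon lattices with almost-planar boundary heights. They also explained [LT1, §5.1.3] why their method should not extend to a graph that has a gaseous phase at some slope. Generic weights produce such a phase as soon as $\mathring N$ contains an integer point. Here we treat all graphs and all weights.

### 1.1. Informal statement of the results

**Theorem 1.1.** *Let $G$ be a periodic bipartite planar graph with positive periodic weights, and let $s\in\mathring N$ be a non-integer slope.*

1. *On the $L\times L$ torus with slope $s$, the inverse spectral gap satisfies*
$$cL^2\le T_{\rm rel}\le CL^2\log^3L.$$
2. *In a domain of size $L$ with almost-planar boundary heights of slope $s$, every initial surface comes within $O(\log^{3/2}L)$ of the plane in time $O(L^2\log^5L)$. The maximal surface needs time at least $cL^2$.*
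3. *If the boundary heights are only required to stay within $O(\log^{3/2}L)$ of the plane, then $cL^2\le T_{\rm mix}\le CL^2\log^5L$. At a gaseous slope the same chain has $T_{\rm mix}\ge e^{cL}$.*

Precise statements are in Section 3. They cover, for instance, the square-octagon lattice and the square lattice with weights of any period.

Three things are not proved here.

- With rigidly frozen boundary heights we control the shape of the surface, but not the distance to equilibrium in total variation.
- For the mixing time on the unconstrained torus we only obtain $O(L^4\log^3L)$.
- We do not treat integer slopes that are liquid. These occur only for non-generic weights [KOS, §5.3].

#### 1.1.1. Earlier work

Luby, Randall and Sinclair [LRS] introduced non-local "tower" dynamics for lozenge and domino tilings, under which the volume between two surfaces is a supermartingale. By comparison this gives polynomial mixing for the Glauber dynamics [RT]. Wilson [W] obtained sharp bounds for the lozenge tower dynamics.

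The bound $L^{2+o(1)}$ for the Glauber dynamics with almost-planar boundary is due to Caputo, Martinelli and Toninelli [CMT] on the hexagonal lattice, and to [LT1] on the other two lattices above. For uniform lozenge tilings it was extended to smooth limit shapes [LT2], and recently to the hexagon by Aggarwal and Toninelli [AT].

All these results rest on the supermartingale of [LRS]. We know of no earlier polynomial bound on the relaxation time in a liquid phase of a model that also has a gaseous phase. In the other direction, Bhakta and Randall [BR] proved slow mixing on the square-octagon lattice for suitable weights.

### 1.2. Outline of the proof and new ideas

*Positive mobility implies a spectral gap.* On the torus the mean height is free to diffuse. If the mobility is positive, it moves by much more than the equilibrium roughness in time $L^2\log^3L$. A stationary surface can therefore act as a piston which, with positive probability, pushes down any surface lying below it. Iterating this gives an exponential tail for the time needed to get below a fixed plane. Since the slowest eigenfunction can be taken increasing, a bound on the gap follows. The argument is a relative of the splitting condition of Dubins and Freedman [DF]. The same piston, on smaller tori, supplies the local step in the mean curvature scheme of [CMT].

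*The mobility is positive.* Consider matchings with two monomers whose separation is one edge plus one period. Periodicity gives two sign-reversing involutions on these "dipoles", and hence a divergence-free flow. We compute the rate at which this flow transports volume. It equals $|\sin\kappa_1|/\pi$, where $\kappa$ is a zero of the characteristic polynomial. Loosely speaking, the flow is a signed substitute for the stationary growth processes known on special lattices [BF, T, CFT].

We then reroute the flow through single rotations, using augmenting paths and canonical paths in the spirit of Jerrum and Sinclair [JS]. A dipole that needs a region of size $r$ has probability $e^{-cr^2/\log r}$, and we reroute it at cost $e^{Cr^{5/3}\log r}$. No prior knowledge of local mixing is needed.

### 1.3. Plan

Section 2 contains definitions and equilibrium estimates, and Section 3 the dynamics and the theorems. Section 4 bounds the mobility from below. Section 5 proves the theorems. The equilibrium estimates are proved in Appendix A.

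## 2. Background on perfect matchings

### 2.1. Slopes and height functions

Throughout, $G$ is a connected bipartite graph without multiple edges. It is drawn in the plane with piecewise smooth edges, so that each face is bounded by a simple cycle. The group $\mathbb Z^2$ acts by colour-preserving translations, with finite quotient $G_1$. Edges carry periodic weights $\nu(e)>0$, and $\nu(M)=\prod_{e\in M}\nu(e)$. For an edge $e=wb$, with $w$ white and $b$ black, let $d_e\in\mathbb Z^2$ be the unit cell of $b$ minus that of $w$.

A *unit flow* is a periodic real function $p$ on edges whose sum at each vertex is $1$. Its *slope* is $\sum_{e\in G_1}p_ed_e$. The Newton polygon $N$ is the set of slopes of non-negative unit flows. To exclude useless edges, we assume that a strictly positive unit flow exists. Each $s\in\mathring N$ is then the slope of a unit flow $p^s\ge c$, with $c>0$ uniform on compact sets.

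Fix a periodic perfect matching $M_0$. Orient the dual edge $x\to y$ crossing $e$ so that the white end of $e$ is on its right. The height functions of a perfect matching $M$ are the integer functions on faces such that
$$h(y)-h(x)=1_M(e)-1_{M_0}(e).$$
An integer function is a height function if and only if
$$h(y)-h(x)\ge-1_{M_0}(e)\quad\text{for all }x\to y.\tag{2.1}$$
Height functions are thus uniformly Lipschitz and stable under $\vee$ and $\wedge$.

Replacing $1_M$ by $p^s$ defines a real function $\bar h_s$. By (2.1), $m_s=\lfloor\bar h_s\rfloor$ is a height function, which we call the *flat* one. It stays within bounded distance of a linear function $\Pi_s$, whose gradient is obtained from $s$ by a fixed translation and a quarter turn. Any other bounded unit flow of slope $s$ gives the same $\Pi_s$.

### 2.2. The torus and the pure phases

A perfect matching $M$ of $G_L=G/L\mathbb Z^2$ satisfies $\sum_{e\in M}d_e=Ln$ for some $n\in\mathbb Z^2$, its *winding*. Let $Z_n$ be the total weight of the matchings of winding $n$. For $s=n/L$, call this set of matchings $\Omega_{L,s}$, and put $\pi(M)=\nu(M)/Z_n$.

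Let $\hat\Omega_{L,s}$ be the set of their height functions, that is, of height functions $h$ for which
$$\tilde h:=h-m_s$$
is $L\mathbb Z^2$-periodic. The *oscillation* $\operatorname{osc}h=\max\tilde h-\min\tilde h$ depends only on the matching.

Let $K(e)=\pm\nu(e)$ be a periodic Kasteleyn matrix. Let $\hat K(k)$ be the matrix of $G_1$ with edge entries $K(e)e^{ik\cdot d_e}$, and let $P(k)=\det\hat K(k)$. For $\theta\in\mathbb C^2$, let $K_\theta$ be the matrix of $G_L$ with entries $K(e)e^{i\theta\cdot d_e/L}$. By Kasteleyn's theorem, the sign of a matching in $\det K_\theta$ depends only on its winding [KOS, §3]. Hence
$$\det K_\theta=\sum_{n'}\pm Z_{n'}e^{in'\cdot\theta}=\prod_{k\in\mathbb K_\theta}P(k),\qquad\mathbb K_\theta=\frac{\theta+2\pi\mathbb Z^2}{L}\bmod2\pi.$$

Multiplying $\nu(e)$ by $e^{B\cdot d_e}$, with $B\in\mathbb R^2$, changes neither $\pi$ nor the dynamics. We use the following result ([KOS, §§3–5]; see also [LT1, §2.3]).

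**Theorem 2.1.** *For each $s\in\mathring N$ one can choose $B=B(s)$ so that*
$$\frac1{(2\pi)^2}\int_{[0,2\pi]^2}\frac{\nabla P}{P}\,dk=is.\tag{2.2}$$
*On $\mathring N\setminus\mathbb Z^2$, the function $B(s)$ is continuous and $P$ has exactly two real zeros $\kappa\ne-\kappa$ modulo $2\pi$. The differentials $\lambda_\pm$ of $P$ at $\pm\kappa$ are invertible as maps $\mathbb R^2\to\mathbb C$.*

An integer slope $s\in\mathring N$ is *gaseous* if $B(s)$ can be chosen so that, in addition, $P$ has no real zero. When working at slope $s$ we always include the factor $e^{B(s)\cdot d_e}$ in $\nu$.

From now on $\mathcal S$ is a compact subset of $\mathring N\setminus\mathbb Z^2$ and $L$ is large. Constants $c,C$ depend only on the weighted graph and on $\mathcal S$, or on the gaseous slope under consideration.

### 2.3. Equilibrium estimates

Let $s=n/L$ belong to $\mathcal S$ or be gaseous. Put $\delta(k)=\operatorname{dist}(\operatorname{Re}k,\pm\kappa)+1/L$ in the first case, and $\delta(k)=1$ in the second. The next proposition lets us compute at fixed winding.

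**Proposition 2.2.** *There is a set $\mathcal R\subset\{\theta\in\mathbb C^2:|\theta|\le C\}$ with the following properties.*

*(i) For $\theta\in\mathcal R$ and $k\in\mathbb K_\theta$, one has $|P(k)|\ge c\,\delta(k)$. If $Q$ is a trigonometric polynomial of bounded degree and coefficients, then*
$$\frac1{L^2}\sum_{k\in\mathbb K_\theta}\frac{Q(k)}{P(k)}=\frac1{(2\pi)^2}\int\frac QP\,dk+O(1/L).$$

*(ii) If a trigonometric polynomial $E$ satisfies $|E(\theta)|\le\eta\,|\det K_\theta|$ on $\mathcal R$, then all its coefficients are at most $C\eta Z_n$ in modulus.*

**Proposition 2.3.** *There is a bounded unit flow $q$ of slope $s$ such that the following holds. Let $a$ be a real function on the edges of $G_L$, with $|a|\le1$ and support of diameter at most $r$, where $2\le r\le CL$. For every $n'$,*
$$\sum_{M\text{ of winding }n'}\nu(M)\exp\Big(\sum_ea(e)(1_M(e)-q_e)\Big)\le CZ_n\exp\big(C\|a\|_2^2\log r\big).$$

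**Corollary 2.4.** $\pi(\operatorname{osc}h\ge u)\le CL^4\exp\big(-c\min(u^2/\log^2L,\,u)\big)$.

*Proof.* Join two faces $x,y$ by dual paths that follow broken lines through the points of a transversal segment of length $|x-y|$ placed midway between them. Averaging over these paths gives
$$\tilde h(y)-\tilde h(x)=\sum_ea(e)(1_M(e)-q_e)+O(1),\qquad|a(e)|\le\frac C{1+\operatorname{dist}(e,\{x,y\})}.$$
Thus $\|a\|_2^2\le C\log L$. Apply Proposition 2.3 to $ta$ with $t=c\min(1,u/\log^2L)$, use Markov's inequality, and sum over $x,y$. ∎

## 3. Dynamics and relaxation time

A rotation at a face $x$ changes $h(x)$ by $\pm1$. Raising $h(x)$ multiplies the weight by a constant $\mathsf r_x$. Give $x$ an "up" Poisson clock of rate $\mathsf r_x/(1+\mathsf r_x)$ and a "down" clock of rate $1/(1+\mathsf r_x)$. When a clock rings, the corresponding rotation is made if it is possible.

The chain is reversible for the weights $\nu$. We write $\mathcal L$ for its generator, $\mathcal E$ for its Dirichlet form, $T_{\rm rel}$ for its inverse spectral gap, and $T_{\rm mix}$ for its worst-case mixing time with threshold $1/(2e)$. Recall that $T_{\rm rel}\le T_{\rm mix}\le T_{\rm rel}(1+\log(1/\min\pi))$.

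**Theorem 3.1.** *For $s\in\mathcal S\cap L^{-1}\mathbb Z^2$, the dynamics on $\Omega_{L,s}$ satisfies*
$$cL^2\le T_{\rm rel}\le CL^2\log^3L.$$

**Theorem 3.2.** *Let $s\in\mathcal S$, and let $\Lambda$ be a set of faces of $G$ of diameter at most $2L$. Freeze the heights outside $\Lambda$ to those of a height function $h^{\rm bc}$ with $|h^{\rm bc}-m_s|\le\log L$. From any initial condition, with probability at least $1-L^{-20}$,*
$$\max_\Lambda|h_t-m_s|\le C\log^{3/2}L\qquad\text{for all }t\in[CL^2\log^5L,\,L^3].$$
*If $\Lambda$ contains a ball of radius $\varepsilon L$, the dynamics started from the maximal configuration has $\max_\Lambda(h_t-m_s)\ge c_\varepsilon L$ at time $t=c_\varepsilon L^2$, with probability tending to one.*

For a non-empty set $F$ of faces of $G_L$ and an integer $H$, let
$$\hat\Omega^{F,H}=\{h\in\hat\Omega_{L,s}:|\tilde h|\le H\text{ on }F\}.$$
The *confined dynamics* suppresses the rotations that would leave this set. Call its reversible measure $\hat\pi$.

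We say that $F$ is a *frame* if, after lifting to the plane, every component of its complement has diameter at most $2L$. Examples are the faces meeting the boundary of the fundamental square, the complement of any domain well inside that square, and the set of all faces (a floor and a ceiling).

**Theorem 3.3.** *Let $F$ be a frame and let $H=\lceil\Gamma\log^{3/2}L\rceil$, where $\Gamma$ is a sufficiently large constant on which $c,C$ may depend. The confined dynamics satisfies:*

*(i) $cL^2\le T_{\rm mix}\le CL^2\log^5L$ if $s\in\mathcal S\cap L^{-1}\mathbb Z^2$;*

*(ii) $T_{\rm mix}\ge e^{cL}$ if $s$ is gaseous.*

### 3.1. Monotonicity and reversibility

**Lemma 3.4.** *(i) Let two evolutions $h_t,g_t$ use the same clocks on a set $Q$ of faces, with $h\le g$ on $Q$ initially. Then $h\le g$ persists on $Q$ as long as the following two conditions hold:*

- *$h\le g$ on the outer boundary $\partial Q$;*
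- *at faces of $Q$ where $h=g$, no constraint suppresses an upward move of $g$ alone or a downward move of $h$ alone.*

*(ii) If $h\le h'$ in $\hat\Omega_{L,s}$, then $h'$ can be reached from $h$ by upward rotations.*

*Proof.* (i) Suppose that $h(x)=g(x)$ and that $h\le g$ at the neighbours of $x$. By (2.1), if $h$ can be raised at $x$ then so can $g$, and if $g$ can be lowered then so can $h$.

(ii) Take $x$ with $h(x)<h'(x)$. If $h$ cannot be raised at $x$, then (2.1) is an equality for some $x\to y$, and so $h(y)<h'(y)$. Continue from $y$. This walk cannot close up on the torus, because the increment of $h-\bar h_s$ along each step is $-p^s_e<0$. It therefore ends at a face where $h<h'$ and $h$ can be raised. Raise it and repeat. ∎

In particular, the torus dynamics and the confined dynamics are irreducible, and both are monotone at the level of heights.

**Lemma 3.5.** *Consider the stationary dynamics on the torus or in $\Lambda$, and let $W(h)=\sum_xc_xh(x)$ with $|c_x|\le C$. For $|\lambda|\le1$,*
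$$\mathbb E\,e^{\lambda(W(h_t)-W(h_0))}\le e^{C\lambda^2L^2t}.$$

*Proof.* This is the forward–backward decomposition of [LZ]. Let $\mathsf M_t=W(h_t)-W(h_0)-\int_0^t\mathcal LW(h_u)\,du$, and let $\mathsf M'_t$ be the same functional of the time-reversed path. The two variables have the same law, and $W(h_t)-W(h_0)=(\mathsf M_t-\mathsf M'_t)/2$. The martingale $\mathsf M$ has bounded jumps occurring at rate $O(L^2)$, so it satisfies the stated bound. Conclude by Cauchy–Schwarz. ∎

## 4. Mapping to a "dipole model"

Fix $s=n/L\in\mathcal S$.

### 4.1. The mobility

Let $V(h)=\sum_x\operatorname{area}(x)\,\tilde h(x)$, the sum running over the faces of $G_L$. Then $V(h+1)=V(h)+L^2$. The drift $\mathcal LV$ is a function on $\Omega_{L,s}$, and it has mean zero by reversibility. Hence
$$\Phi=\lim_{t\to\infty}e^{t\mathcal L}V=V+\chi$$
exists, where $\chi$ is a function on $\Omega_{L,s}$ of mean zero.

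The function $\Phi$ is harmonic. It is increasing by Lemma 3.4, and $\Phi(h+1)=\Phi(h)+L^2$. Since $\operatorname{osc}h\le CL$, it follows that $\|\chi\|_\infty\le CL^3$. The increment $\nabla_x\Phi$ under a rotation at $x$ depends only on the matching, so $\mathcal E(\Phi)$ is well defined. The ratio $\mathcal E(\Phi)/L^2$ is the finite-volume Green–Kubo mobility.

**Theorem 4.1.** $\mathcal E(\Phi)\ge cL^2$.

Since $\kappa\ne-\kappa$ modulo $2\pi$, we may assume, after exchanging the axes if necessary, that $|\sin\kappa_1|\ge c$. Put $v=(1,0)$.

### 4.2. From dimers to dipoles

A *dipole* is a matching $D$ of $G_L$ that covers all vertices except $w$ and $b+v$, for some edge $wb$. Its winding $n(D)\in\mathbb Z^2$ is defined by
$$\sum_{e\in D}d_e+d_{wb}+v=Ln(D).$$
Let $\mathcal D$ be the set of dipoles of winding $n$. Together with $w\mapsto b+v$, a dipole gives a bijection from white to black vertices, of sign $\operatorname{sgn}D$. Set
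$$\omega(D)=\operatorname{sgn}D\cdot K(wb)\prod_{e\in D}K(e).$$

There are two natural moves.

- The vertex $w+v$ is matched to some $b'+v$. Match it to $b+v$ instead. This gives a dipole $\alpha D$, associated with the edge $wb'$.
- The vertex $b$ is matched to some $w'$. Match it to $w$ instead. This gives a dipole $\beta D$, associated with the edge $w'b$.

Both maps are involutions and preserve the winding. Each composes the bijection with a transposition, and each preserves the product of Kasteleyn entries. For $\alpha$, the last point uses periodicity. Therefore
$$\omega(\alpha D)=\omega(\beta D)=-\omega(D).\tag{4.1}$$

Let $y(D)$ be the second coordinate of the vector $b-w\in\mathbb R^2$.

**Lemma 4.2.** $\big|\sum_{D\in\mathcal D}\omega(D)y(D)\big|=L^2Z_n\big(|\sin\kappa_1|/\pi+O(1/L)\big)$.

*Proof.* The difference between $y(D)$ and the second coordinate $d^{(2)}_{wb}$ is a function of $b$ minus a function of $w$. Since $\beta$ fixes $b$ and $\alpha$ fixes $w$, (4.1) lets us replace $y(D)$ by $d^{(2)}_{wb}$.

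Let $K'_\theta$ have entries $d^{(2)}_{wb}K(wb)e^{i\theta\cdot(d_{wb}+v)/L}$ at the positions $(w,b+v)$. Its symbol is $-ie^{ik_1}\partial_2\hat K$. Differentiating $\det(K_\theta+\epsilon K'_\theta)$ at $\epsilon=0$ gives
$$\sum_{\text{all }D}\omega(D)\,d^{(2)}_{wb}\,e^{in(D)\cdot\theta}=\det K_\theta\sum_{k\in\mathbb K_\theta}e^{ik_1}\frac{\partial_2P(k)}{iP(k)}.$$
By Proposition 2.2(i), on $\mathcal R$ the last sum equals $L^2(J+O(1/L))$, where
$$J=\frac1{2\pi}\int_0^{2\pi}e^{ik_1}\operatorname{wind}P(k_1,\cdot)\,dk_1.$$
Here $\operatorname{wind}P(k_1,\cdot)$ is the winding number around $0$. It is piecewise constant, with opposite unit jumps at $\pm\kappa_1$. Hence $|J|=|\sin\kappa_1|/\pi$. Subtract $L^2J\det K_\theta$ from both sides and apply Proposition 2.2(ii) to the coefficient of $e^{in\cdot\theta}$. ∎

### 4.3. Removing the monomers

In this subsection $s$ may also be gaseous. Fix a white vertex $w$ and a black vertex $b^*$ at bounded distance, and let $D$ be a matching of all other vertices of $G_L$.

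An *augmenting path* is a simple path from $w$ to $b^*$ whose edges lie alternately outside and inside $D$. One exists in $D\triangle M_0$. Choose a shortest one, $\gamma_D$. Let $\ell(D)$ be the number of its edges in $D$, and let $\rho D=D\triangle\gamma_D$, a perfect matching.

**Lemma 4.3.** *One has $\ell(D)\le CL$. For all $\ell$ and $n'$, the total weight of the matchings $D$ with $\ell(D)=\ell$ and $\rho D$ of winding $n'$ is at most*
$$CZ_n\exp\big(-c\,\ell^2/\log(\ell+2)\big).$$

*Proof.* A given $M=\rho D$ comes from at most $C^{\ell+1}$ such matchings $D$, each of weight at most $C^{\ell+1}\nu(M)$. As $Z_{n'}\le CZ_n$ by Proposition 2.3, we may assume that $\ell$ is large. We show that $M$ is then very atypical.

*Step 1: growing sets.* Consider walks from $w$ that go from white to black along any edge, and from black to white along edges of $D$. For $0\le j<\ell$, let $S_j$ be the set of vertices reached with at most $j$ steps of the second kind. This set is connected and does not contain $b^*$. Every edge of its edge boundary $\partial S_j$ has its black end in $S_j$.

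Count the black vertices of $S_j$ minus the white ones, first with $D$ and then with $p^s$. This gives
$$|D\cap\partial S_j|-1=\sum_{e\in\partial S_j}p^s_e\ge c\,|\partial S_j|.$$
The edges of $D\cap\partial S_j$ lead to distinct vertices of $S_{j+1}\setminus S_j$. In particular, the sets $D\cap\partial S_j$ are disjoint. By the isoperimetric inequality on the torus,
$$|S_{j+1}|-|S_j|\ge c\min(|S_j|,|S_j^c|)^{1/2}.$$
It follows that $\ell\le CL$ and $|S_j|\ge cj^2$. Running the walks backwards from $b^*$ shows in the same way that $S_j^c$ contains a connected set of at least $c(\ell-j-1)^2$ vertices, including $b^*$.

*Step 2: a dual path crossing few dimers.* Let $r=\varepsilon\ell$, with $\varepsilon$ a small constant. For $\ell/3\le j\le2\ell/3$, both connected sets leave the ball of radius $2r$ around $w$. By disjointness, we can choose such a $j$ so that $D\cap\partial S_j$ has at most $Cr^2/\ell=C\varepsilon r$ edges in this ball. The path $\gamma_D$, being shortest, crosses $\partial S_j$ only along an edge of $D$. So the same bound holds for $M\cap\partial S_j$.

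Any circuit in the ball surrounding $w$ and $b^*$ meets both connected sets, and hence uses an edge of $\partial S_j$. By planar duality, the duals of the edges of $\partial S_j$ connect a face $x$ near $w$ to distance $r$. With the orientation of Section 2.1, these dual edges have equal in-degree and out-degree at every face. They therefore contain a simple *directed* path inside the ball, from $x$ to a face $y$ at distance about $r$ from $w$. Summing $1_M-p^s$ along it, we find that a height function $h$ of $M$ satisfies
$$(h-\bar h_s)(y)-(h-\bar h_s)(x)\le C\varepsilon r-cr\le-c'r.$$

*Step 3: large deviations.* Heights are Lipschitz, so this inequality survives, with $c'/2$ in place of $c'$, when $(x,y)$ is translated by any integer vector of length at most $\varepsilon'r$. Average over these translations, computing the height difference along translates of a dual path of length $O(r)$. We get
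$$\sum_ea(e)(1_M(e)-q_e)\le-cr,$$
where $a$ depends only on $(x,y)$, satisfies $|a|\le C/r$, and has support of diameter $O(r)$. Proposition 2.3, applied to $-(c''r/\log r)\,a$, bounds the total weight of such $M$ by $CZ_ne^{-cr^2/\log r}$. The $O(r^2)$ choices of $(x,y)$ and the factors $C^{\ell+1}$ are absorbed in the exponential. ∎

### 4.4. Paths of rotations

**Lemma 4.4.** *Fix $C_0$. Let $M,M'\in\Omega_{L,s}$ satisfy $|M\triangle M'|\le C_0r$. Suppose that they have heights $h,h'$ which agree outside a ball $\mathcal B$ of radius $r\in[2,L/4]$, with $|h-h'|\le C_0$. Then $M$ and $M'$ are joined by at most $Cr^2$ rotations in $\mathcal B$, through matchings that differ from $M$ in at most $Cr^{5/3}$ edges.*

*Proof.* The matching of $h\vee h'$ agrees with $M$ outside $M\triangle M'$. Passing through it, we may assume that $h\le h'$.

We sweep the ball with a plane that is nowhere close to $h$ on a large set. Take $k=\lceil r^{1/3}\rceil$ equally spaced slopes $s_i$ on a fixed segment in $\mathring N$. For a large constant $C_1$, let $E_i$ be the largest of the sets
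$$\{x\in\mathcal B:|h(x)-m_{s_i}(x)-j|\le C_1\},\qquad j\in\mathbb Z.$$
For $i\ne i'$, the set $E_i\cap E_{i'}$ lies in a strip of width $Ck$. Hence $\sum_i|E_i|\le Cr^2+Ck^3r$, and some $i$ has $|E_i|\le Cr^{5/3}$.

For this $i$, set $g_j=(h\vee(m_{s_i}+j))\wedge h'$ in $\mathcal B$, and $g_j=h$ elsewhere on the torus. These height functions increase from $h$ to $h'$. Join consecutive ones using Lemma 3.4(ii).

If $g_j\le g\le g_{j+1}$, then $g=h$ wherever $h>m_{s_i}+j$, and $g=h'$ wherever $h'\le m_{s_i}+j$. Thus every edge has the same state as in $M$ or in $M'$, except for edges bordering a set of at most $|E_i|$ faces. ∎

### 4.5. Proof of Theorem 4.1

Call $D\in\mathcal D$ *short* if $\ell(D)\le c_0L$, with $c_0$ small. Then $\gamma_D$ lifts to a path from $w$ to $b+v$ in the plane, and $\rho D\in\Omega_{L,s}$. By Lemma 4.3, the other dipoles have total weight at most $Z_ne^{-cL^2/\log L}$.

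*The volume carried by the flow.* View matchings as 1-chains oriented from white to black, so that $\rho D=D+\gamma_D$. Consider two more curves from $w$ to $b+v$:

- $\sigma_D$ is the edge $wb$ followed by the straight segment from $b$ to $b+v$;
- $\sigma'_D$ is the straight segment from $w$ to $w+v$ followed by the translate of $wb$.

By construction, $\beta D-D=\sigma_D-\sigma_{\beta D}$ and $\alpha D-D=\sigma'_D-\sigma'_{\alpha D}$. Therefore
$$\begin{aligned}\rho\beta D-\rho D&=(\gamma_{\beta D}-\sigma_{\beta D})-(\gamma_D-\sigma_D),\\ \rho\alpha D-\rho D&=(\gamma_{\alpha D}-\sigma'_{\alpha D})-(\gamma_D-\sigma'_D).\end{aligned}\tag{4.2}$$

Suppose that $D$ and $D'\in\{\alpha D,\beta D\}$ are both short. Choose heights $h,h'$ of $\rho D,\rho D'$ that agree far from the dipoles, and put $\Delta(D,D')=\Phi(h')-\Phi(h)$. The function $h'-h$ is the clockwise winding number of the cycle (4.2).

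Each bracket in (4.2) is a simple path closed up by one of finitely many curves, up to translation. Its winding number is bounded: if that curve is replaced by a path of bounded length in $G$, the cycle splits into boundedly many simple cycles. Thus $|h'-h|\le C$.

For short $D$, define
$$u(D)=\chi(\rho D)+\operatorname{Area}(\gamma_D-\sigma_D),\qquad u'(D)=\chi(\rho D)+\operatorname{Area}(\gamma_D-\sigma'_D),$$
where Area is the integral of the clockwise winding number. By (4.2),
$$\Delta(D,\beta D)=u(\beta D)-u(D),\qquad\Delta(D,\alpha D)=u'(\alpha D)-u'(D).$$
Moreover, $u'(D)-u(D)=\operatorname{Area}(\sigma_D-\sigma'_D)=y(D)$, the signed area of a parallelogram. For the remaining dipoles set $u=0$ and $u'=y$. Then (4.1) gives
$$\sum_{D\in\mathcal D}\omega(D)\Big[\big(u'(\alpha D)-u'(D)\big)-\big(u(\beta D)-u(D)\big)\Big]=-2\sum_{D\in\mathcal D}\omega(D)y(D).$$
Since $|u|,|u'|\le CL^3$, terms involving a dipole that is not short are negligible. Lemma 4.2 now yields
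$$\frac1{Z_n}\sum_{\text{short pairs }(D,D')}|\omega(D)|\,|\Delta(D,D')|\ge cL^2.\tag{4.3}$$

*Rerouting.* By symmetry we may keep only the pairs with $\ell(D)\ge\ell(D')$. For a pair with $\ell(D)=\ell$, join $\rho D$ to $\rho D'$ by Lemma 4.4 with $r=C(\ell+1)$. Let $J_\ell(M,x)$ be the sum of $|\omega(D)|/Z_n$ over all occurrences, in these paths, of the rotation at $x$ starting from $M$.

Any $D$ contributing to $J_\ell(M,x)$ differs from $M$ in at most $Cr^{5/3}$ edges, all within distance $Cr$ of $x$. This bounds both the number of such $D$ and their weights, and gives
$$J_\ell(M,x)\le e^{Cr^{5/3}\log r}\,\pi(M).$$
On the other hand, Lemma 4.3, summed over the $O(L^2)$ positions of the dipole, gives
$$\sum_{M,x}J_\ell(M,x)\le CL^2e^{-cr^2/\log r}.$$
Together these imply $\sum_{M,x}J_\ell(M,x)^2/\pi(M)\le CL^2e^{-cr^2/\log r}$. By (4.3) and Cauchy–Schwarz,
$$cL^2\le\sum_\ell\sum_{M,x}J_\ell(M,x)\,|\nabla_x\Phi(M)|\le CL\,\mathcal E(\Phi)^{1/2}.\qquad∎$$

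## 5. Proof of the main theorems

### 5.1. A stationary piston

Call $V(h)/L^2$ the *mean height*.

**Lemma 5.1.** *There is $c_1>0$ such that, for $s\in\mathcal S\cap L^{-1}\mathbb Z^2$ and $u\ge1$, the mean height of the stationary torus dynamics has dropped by at least $u$ at time $(Lu/c_1)^2$, with probability at least $c_1$. The same holds for a rise.*

*Proof.* Let $X_t$ be the change of mean height, and let $\mathsf M_t=\Phi(h_t)-\Phi(h_0)$. Since $\mathsf M$ is a martingale, $\mathbb E[\mathsf M_t\chi(h_0)]=0$. Time reversal changes the sign of $\mathsf M_t$, so also $\mathbb E[\mathsf M_t\chi(h_t)]=0$. By Theorem 4.1,
$$L^4\,\mathbb EX_t^2=\mathbb E\mathsf M_t^2+\mathbb E(\chi(h_t)-\chi(h_0))^2\ge2t\,\mathcal E(\Phi)\ge cL^2t.$$
Lemma 3.5 gives $\mathbb EX_t^4\le C(t/L^2)^2$ for $t\ge1$. The law of $X_t$ is symmetric by reversibility. The Paley–Zygmund inequality concludes the proof. ∎

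Fix $A=\lceil C_2\log^{3/2}L\rceil$ with $C_2$ large. Consider a stationary dynamics $g_t$ on a torus of side between $\sqrt L$ and $4L$, either free or with one face frozen; both preserve $\pi$. Corollary 2.4 and a union bound over the clock rings give, for every $k\ge1$,
$$\mathbb P(\operatorname{osc}g_t>kA\text{ for some }t\le L^3)\le L^{-100k}.\tag{5.1}$$

### 5.2. Relaxation time upper bound

**Proposition 5.2.** *Let $s\in\mathcal S\cap L^{-1}\mathbb Z^2$, let $F$ be any non-empty set of faces, and let $C_3A\le H\le\log^2L$, with $C_3$ large. For the confined dynamics, the hitting time $\tau$ of $\{h\le m_s\}$ satisfies*
$$\mathbb P_h(\tau>t)\le C\exp\Big(\frac{(\max\tilde h)_+}{H}-\frac{ct}{L^2H^2}\Big).\tag{5.2}$$
*The mirror bound holds for $\{h\ge m_s\}$. Moreover, $T_{\rm rel}\le CL^2H^2$.*

*Proof.* Put $a(h)=\max(\max\tilde h,2H)$ and $T=(5LH/c_1)^2$. Start from $h_0\not\le m_s$, and let $a=a(h_0)$ and $a'=\max(a-4H,0)$.

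*The surface hardly rises.* Freeze a face $x_0\in F$ at height $m_s(x_0)+a+kA$, and run a stationary dynamics $g$ with the clocks of $h$. While $\operatorname{osc}g\le kA$, we have $a\le\tilde g\le a+2kA$, and Lemma 3.4 gives $h\le g$. Hence
$$\mathbb P\big(\max\tilde h_t>a+2kA\text{ for some }t\le T\big)\le L^{-100k}.\tag{5.3}$$

*The surface falls with positive probability.* Now let $g$ be a free stationary dynamics with the clocks of $h$ and initial mean height in $[a+A,a+A+1)$. By Lemma 5.1 and (5.1), with probability at least $c_1/2$ its oscillation stays at most $A$ and its mean height falls to $a'-A$ by time $T$.

Up to the first such moment, $\tilde g\ge-2A-1>-H$. The constraint on $h$ therefore cannot break the order, and $h\le g$. At that moment $\max\tilde h\le a'$.

*A Lyapunov function.* Let $\psi(h)=e^{a(h)/H}$ if $h\not\le m_s$, and $\psi(h)=0$ otherwise. Let $\varsigma$ be the first time at which $\max\tilde h\le a'$, capped at $T$. If level $a'$ is reached, then either $a\le4H$ and $\psi(h_\varsigma)=0$, or $a(h_\varsigma)\le a-2H$. With (5.3), this gives
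$$\frac{\mathbb E\psi(h_\varsigma)}{\psi(h_0)}\le\frac{c_1}2e^{-2}+\Big(1-\frac{c_1}2\Big)e^{2A/H}+\sum_{k\ge1}L^{-100k}e^{2(k+1)A/H}\le1-c,$$
provided $C_3$ is large. Since $\psi\ge1$ before $\tau$, the strong Markov property gives $\mathbb P_h(\tau>jT)\le\psi(h)(1-c)^j$. This is (5.2). The mirror bound has the same proof.

*The gap.* Increasing functions span all functions on $\hat\Omega^{F,H}$. So some increasing $f_0$ has a non-zero projection $f$ on the eigenspace of $-1/T_{\rm rel}$. The function
$$f=\lim_{t\to\infty}e^{t/T_{\rm rel}}\big(e^{t\mathcal L}f_0-\hat\pi(f_0)\big)$$
is increasing and has mean zero.

Suppose that $f(m_s)\le0$; the other case is symmetric. Then $f\le0$ on $\{h\le m_s\}$. For $h$ with $f(h)>0$, optional stopping gives
$$f(h)=\mathbb E_h\big[e^{(t\wedge\tau)/T_{\rm rel}}f(h_{t\wedge\tau})\big]\le e^{t/T_{\rm rel}}\|f\|_\infty\,\mathbb P_h(\tau>t).$$
Letting $t\to\infty$ and using (5.2), we get $T_{\rm rel}\le CL^2H^2$. ∎

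*Proof of the upper bound in Theorem 3.1.* Take $F$ to be a single face and $H=\lceil C_3A\rceil$. Each matching has exactly $2H+1$ heights in $\hat\Omega^{F,H}$, so $\hat\pi$ projects to $\pi$. A function of the matching has the same variance under both measures, and its confined Dirichlet form is at most $\mathcal E$. The relaxation time on $\Omega_{L,s}$ is thus at most that of the confined chain. ∎

### 5.3. Flattening by curvature

We follow the shrinking-cap scheme of [CMT] (see also [LT1, §5.1.2]). The local mixing estimate used there is replaced by the next lemma. Its plane $\Pi$ may have any slope in a small fixed neighbourhood of $\mathcal S$.

**Lemma 5.3.** *Let $Q\subset\Lambda$ lie in a ball of radius $r\in[\sqrt L,L]$, let $\Pi$ be an affine function, and let $t_0\ge0$. Outside an event of probability $L^{-50}$, the following implication holds. If $h_t\le\Pi$ on $\partial Q$ and $h_t\le\Pi+10A$ on $Q$ for all $t\in[t_0,L^3]$, then*
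$$h_t\le\Pi+5A\text{ on }Q\qquad\text{for all }t\in[t_0+Cr^2A^2\log L,\,L^3].$$

*Proof.* Let $L'=\lceil3r\rceil$. Rounding the slope of $\Pi$ to $\mathbb Z^2/L'$ gives a flat height function $m'$, shifted by an integer, with $\Pi\le m'\le\Pi+C$ on $Q\cup\partial Q$. We run dynamics on $G_{L'}$ with this slope, using the clocks of $h$ on $Q$ and fresh clocks elsewhere. Their heights are measured from $m'$.

Cut the time after $t_0$ into intervals of length $(10AL'/c_1)^2$. At the start of each interval, launch a new free stationary surface $g$ with mean height in $[11A,11A+1)$. With probability at least $c_1/2$, independently for each interval, its oscillation stays at most $A$ and its mean height falls to $A+1$ during the interval.

Until that moment $g\ge m'$, so $h\le g$ on $Q$ by Lemma 3.4. At that moment $h\le m'+2A+1$ on $Q$. One of the first $C\log L$ attempts succeeds, except with probability $L^{-60}$.

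Also run, from time $t_0$, a stationary surface $g'$ with one face outside $Q$ frozen at height $m'+3A+1$. By (5.1), $m'+2A+1\le g'\le m'+4A+1$ throughout. From the successful moment onwards, $h\le g'$ on $Q$. ∎

*Proof of the upper bound in Theorem 3.2.* Place the origin in $\Lambda$. Let $\psi_u(x)=u(1-|x|^2/R^2)$, with $R=C_4L$. Choose $u_0=CL$ so that every configuration satisfies $h\le\Pi_s+u_0/2$ on $\Lambda$. Then take $C_4$ so large that, for $|x|\le5L$ and $u\le u_0$, we have $\psi_u\ge u/2$ and the slope of $\Pi_s+\psi_u$ is in the allowed neighbourhood of $\mathcal S$.

Suppose that $10C_4^2A\le u\le u_0$, and that $h_t\le\Pi_s+\psi_u$ on $\Lambda$ for all $t\in[t_0,L^3]$. Given $x\in\Lambda$, let
$$r=R\sqrt{10A/u}\in[\sqrt L,L],$$
and let $Q$ consist of the faces of $\Lambda$ within distance $r$ of $x$. Let $\Pi+10A$ be the tangent plane to $\Pi_s+\psi_u$ at $x$. Then
$$(\Pi_s+\psi_u)(y)=\Pi(y)+10A\big(1-|y-x|^2/r^2\big).$$
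Hence $h_t\le\Pi+10A$ on $Q$, and $h_t\le\Pi$ on $\partial Q\cap\Lambda$. On $\partial Q\setminus\Lambda$ we have $h_t\le\Pi_s+A\le\Pi_s+u/2-10A\le\Pi$.

Apply Lemma 5.3 for every $x$. After a further time $CL^2A^3(\log L)/u$, we get $h_t\le\Pi_s+\psi_u-5A\le\Pi_s+\psi_{u-A}$ on $\Lambda$.

Iterate over $u=u_0,u_0-A,\dots$ until $u<10C_4^2A$. The total time is $O(L^2A^2\log^2L)=O(L^2\log^5L)$, and the total failure probability is $O(L^{-47})$. The bound on $h_t$ from below is symmetric. ∎

*Proof of Theorem 3.3(i).* A matching has at most $2H+1$ heights in $\hat\Omega^{F,H}$. If its oscillation is at most $A$, at least $H-A$ of them satisfy $0\le\tilde h\le H$, and at least $H-A$ satisfy $-H\le\tilde h\le0$. Corollary 2.4 therefore gives the following, at gaseous slopes as well:

(a) the projection of $\hat\pi$ has density at most $4$ with respect to $\pi$;

(b) $\hat\pi(h\ge m_s)\ge1/4$ and $\hat\pi(h\le m_s)\ge1/4$;

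(c) any $f$ with $f(h+1)=f(h)+1$ has $\operatorname{Var}_{\hat\pi}f\ge c$.

The function $V/L^2$ has Dirichlet form $O(L^{-2})$, so (c) gives the lower bound.

For the upper bound, start from the maximal configuration. In each component of the complement of $F$, the chain is dominated by the one with frozen boundary $m_s+H$. By Theorem 3.2, $\max\tilde h\le CH$ at time $CL^2\log^5L$. By (5.2), the chain then hits $\{h\le m_s\}$ within a further time $CL^2H^2\log L$. These steps fail with probability $O(L^{-15})$.

At the hitting time, start a dominating copy with law $\hat\pi(\cdot\mid h\ge m_s)$. By (b) and Proposition 5.2, after another time $CL^2H^2\log L$ this copy is within $L^{-15}$ of $\hat\pi$. Since $|V|\le CL^3$, at $t=CL^2\log^5L$ we have
$$\mathbb EV(h_t^{\max})\le\hat\pi(V)+CL^{-12}.$$
Symmetrically, $\mathbb EV(h_t^{\min})\ge\hat\pi(V)-CL^{-12}$. With common clocks, $V(h_t^{\max})-V(h_t^{\min})\ge c$ unless all evolutions have coalesced. They have thus coalesced with probability $1-O(L^{-12})$. ∎

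### 5.4. Gaseous phases

*Proof of Theorem 3.3(ii).* We show in Appendix A that, at a gaseous slope $s=n/L$,
$$\sum_{n'\ne n}Z_{n'}\le e^{-cL}Z_n.\tag{5.4}$$

For $h,h'\in\hat\Omega_{L,s}$, let $\varphi(h,h')$ be the largest $j$ such that $\{h-h'\ge j\}$ contains a non-contractible closed dual path. Let $f(h)$ be the average of $\varphi(h,h')$ over $h'$ with law $\pi$, normalised to vanish at a fixed face. Then $f(h+1)=f(h)+1$, and a rotation changes $\varphi$ by at most $1$.

By (a) and (c), it suffices to prove that $\mathcal E(f)\le e^{-cL}$. This follows from the next claim: for each face $x$, the $\pi\otimes\pi$-probability that $h$ can be raised at $x$, and that doing so changes $\varphi$, is at most $e^{-cL}$.

Let $M,M'$ be the two matchings. Suppose first that $M\triangle M'$ has a non-contractible loop. Exchanging the matchings along it preserves the product of the weights and changes both windings. This map is at most $CL^2$-to-one, so (5.4) bounds the probability of this case.

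Suppose now that all loops are contractible, and lift them to the plane. They are vertex-disjoint. The faces lying outside all loops form a connected periodic set, on which $h-h'=\varphi(h,h')$. If raising $x$ increases $\varphi$, there is an unbounded dual path each of whose faces is a lift of $x$ or lies inside a loop. Some loop then touches two distinct lifts of $x$. It contains an arc $\eta$ joining two distinct lifts, with no interior vertex on any lift.

Since $M$ can be rotated at $x$, it matches the vertices of $x$ among themselves. So $\eta$ begins and ends with edges of $M'$, and its endpoints $w,b$ have opposite colours. Exchange $M$ and $M'$ along $\eta$, and rematch the other vertices of $x$ along the boundary of $x$ in the first matching. This produces a perfect matching of winding different from $n$, together with a matching of $G_L\setminus\{w,b\}$.

The product of the weights changes by a bounded factor. The map is boundedly-many-to-one, since $\eta$ is the alternating path starting at $w$ in the new pair. By Lemma 4.3, the matchings of $G_L\setminus\{w,b\}$ have total weight at most $CL^2Z_n$. With (5.4), the claim follows. ∎

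### 5.5. Lower bounds

*Theorem 3.1.* Let $x_1(e)$ be the first coordinate of the cell of the white end of $e$, and put
$$Y(M)=\sum_{e\in M}d^{(2)}_e\,e^{2\pi ix_1(e)/L}.$$
By translation invariance, $\pi(Y)=0$. The alternating sum of $d_e$ around a face vanishes, so a rotation changes $Y$ by $O(1/L)$. The real and imaginary parts of $Y$ thus have Dirichlet form $O(1)$. Lemma A.1 gives $\pi(|Y|^2)\ge cL^2$, whence $T_{\rm rel}\ge cL^2$. ∎

*Theorem 3.2.* Take three slopes surrounding $s$. The minimum of three suitably shifted flat functions with these slopes is a pyramid that rises by $c_\varepsilon L$ above $m_s$ and lies below $h^{\rm bc}$ outside the given ball. Its maximum with $h^{\rm bc}$ is an allowed configuration. Hence the maximal configuration exceeds $m_s$ by $c_\varepsilon L$ on a ball of radius $c_\varepsilon L$.

Let $W$ be the sum of the heights in this ball. By Lemma 3.5, the stationary probability that $W$ drops by $c'_\varepsilon L^3$ in time $\eta L^2$ is at most $e^{-c''_\varepsilon L^2/\eta}$. The maximal configuration has stationary probability at least $e^{-CL^2}$. For small $\eta$, such a drop is therefore unlikely from the maximal configuration too. ∎

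## Appendix A. Computations at fixed winding

### A.1. Proof of Proposition 2.2

Let $\mathcal Z(\theta)=e^{-in\cdot\theta}\det K_\theta$ and $\mathcal Z^*=\max_{\mathbb R^2}|\mathcal Z|$.

*Gaseous slopes.* By (2.2), the function $e^{-is\cdot k}P(k)$ has a periodic analytic logarithm. Its Riemann sums converge exponentially fast, so $\mathcal Z$ is constant on $\mathbb R^2$ up to a factor $1+O(e^{-cL})$. This proves (5.4), and also the proposition with $\mathcal R=[0,2\pi]^2$.

Now let $s\in\mathcal S$. Extend $\lambda_\pm$ to complex linear forms. On $\mathbb R^2$ we have $\lambda_-=-\overline{\lambda_+}$, so the two forms are coordinates on $\mathbb C^2$. Call $\theta$ *$R$-regular* if $|\theta|\le R$ and
$$|\lambda_\pm(\theta\mp L\kappa+2\pi j)|\ge1/R\qquad\text{for all }j\in\mathbb Z^2\text{ and both signs}.$$
In the next two steps, constants may depend on $R$.

*Step 1: property (i) at regular points.* For $k=\pm\kappa+z/L$ with $z$ bounded, $P(k)=\lambda_\pm(z)/L+O(L^{-2})$. Farther from the zeros, $|P(k)|\ge|P(\operatorname{Re}k)|-C/L$. Hence $|P(k)|\ge c\delta(k)$.

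Put $\Psi=Q/P$, and tile the real torus by squares of side $2\pi/L$ centred at the points $\operatorname{Re}k$. The $O(1)$ squares within distance $C/L$ of $\pm\kappa$ contribute $O(1/L)$ to both the sum and the integral. On any other square, $\Psi(k)$ equals the average of $\Psi+iL^{-1}\operatorname{Im}\theta\cdot\nabla\Psi$, up to an error $O(L^{-2}\delta(k)^{-3})$. These errors contribute $O(1/L)$ in total. The gradient term integrates to a boundary term, which is also $O(1/L)$.

*Step 2: the size of $\mathcal Z$.* By Step 1 and (2.2),
$$\nabla\log\mathcal Z=\frac1L\sum_{k\in\mathbb K_\theta}\frac{\nabla P}P(k)-in=O(1)$$
at regular points. In the coordinates $\lambda_\pm$, regularity means avoiding a lattice in each coordinate. So any two $R$-regular points are joined by a path of bounded length consisting of $R'$-regular points, and the values of $|\mathcal Z|$ at regular points are all comparable.

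Every $\theta$ in a given bounded set is the centre of a circle $\{\theta+(z,0):|z|=\varrho\}$, with $\varrho\in[1,2]$, made of $R$-regular points for a suitable $R$. By the maximum principle, $|\mathcal Z|\asymp\mathcal Z^*$ at regular points, and $|\mathcal Z|\le C\mathcal Z^*$ on bounded sets.

Let $\mathcal R$ be the set of $R$-regular points, with $R$ large enough to provide such circles around $[0,2\pi]^2$. The maximum principle, applied to $e^{-in\cdot\theta}E(\theta)$, gives (ii) with $\mathcal Z^*$ in place of $Z_n$.

*Step 3: $Z_n\ge c\mathcal Z^*$.* For fixed weights this reflects the discrete Gaussian law of the winding [BdT, KSW]. We give a short proof that is uniform in $s$.

Suppose that the bound fails. Along a sequence $L\to\infty$, we may assume that $s$ converges, that $L\kappa\to\theta_0$ modulo $2\pi$, and that $\mathcal Z/\mathcal Z^*\to f$ locally uniformly. The limit $f$ is entire, $2\pi\mathbb Z^2$-periodic and non-zero, and its constant Fourier coefficient vanishes.

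The terms of $\nabla^3\log\mathcal Z=L^{-3}\sum_k\nabla^3\log P(k)$ are $O((L\delta(k))^{-3})$. Dominated convergence gives
$$\nabla^3\log f(\theta)=2\sum_\pm\sum_{j\in\mathbb Z^2}\frac{\lambda_\pm^{\otimes3}}{\lambda_\pm(\theta\mp\theta_0+2\pi j)^3}.$$
Therefore
$$f(\theta)=e^{\mathsf q(\theta)}\,\sigma_+\big(\lambda_+(\theta-\theta_0)\big)\,\sigma_-\big(\lambda_-(\theta+\theta_0)\big),$$
where $\mathsf q$ is a polynomial of degree at most two and $\sigma_\pm$ are the Weierstrass sigma functions of the lattices $\lambda_\pm(2\pi\mathbb Z^2)$.

Let $\eta_\pm$ be their quasi-period maps, and let $\mathsf b$ be the Hessian of $\mathsf q$. Periodicity of $f$ under $p\in2\pi\mathbb Z^2$ implies
$$\mathsf b(p,\cdot)+\eta_+(\lambda_+p)\,\lambda_++\eta_-(\lambda_-p)\,\lambda_-=0.$$
Given $p'\in2\pi\mathbb Z^2$, define $\xi\in\mathbb C^2$ by $\lambda_+\xi=\lambda_+p'$ and $\lambda_-\xi=0$. Then $f(\theta+\xi)=\mathrm{const}\cdot e^{l(\theta)}f(\theta)$, where $l=\mathsf b(\xi,\cdot)+\eta_+(\lambda_+p')\lambda_+$. By the previous display and Legendre's relation,
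$$l(p)=\eta_+(\lambda_+p')\,\lambda_+p-\eta_+(\lambda_+p)\,\lambda_+p'=\pm2\pi i\det\Big(\frac p{2\pi},\frac{p'}{2\pi}\Big).$$
The two basic choices of $p'$ thus give $l(\theta)=\pm i\theta_1$ and $l(\theta)=\pm i\theta_2$. The support of the Fourier series of $f$ is therefore invariant under $\mathbb Z^2$. Being non-empty, it contains $0$, a contradiction. ∎

### A.2. Proof of Proposition 2.3

For $e=wb$, define
$$q_e=\frac{K(e)}{(2\pi)^2}\int e^{ik\cdot d_e}\hat K(k)^{-1}_{b,w}\,dk.$$
This is a bounded real unit flow, and its slope is $s$ by (2.2). For $\theta\in\mathcal R$, Fourier inversion and Proposition 2.2(i) give
$$K_\theta(e)K_\theta^{-1}(b,w)=q_e+O(1/L).$$

We also have
$$\sum_{b:\,|b-w|\le Cr}|K_\theta^{-1}(b,w)|^2\le C\log r,\tag{A.1}$$
and the same with the sum taken over $w$. Indeed, $\|\hat K(k)^{-1}\|\le C/\delta(k)$. The modes with $\delta(k)\ge1/r$ contribute $O(\log r)$ by Parseval's identity. The other modes contribute $O(1/r)$ to each entry.

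Let $K^a_\theta$ be $K_\theta$ with its entries multiplied by $e^{a(e)}$, and put $u_e=e^{a(e)}-1$. Then $\det K_\theta^a=\det K_\theta\cdot\det(I+\mathsf X)$, where
$$\mathsf X_{ee'}=\sqrt{u_e}\,K_\theta(e)\,K_\theta^{-1}(b_e,w_{e'})\sqrt{u_{e'}}.$$
Every matrix satisfies Carleman's inequality
$$|\det(I+\mathsf X)|\le\exp\big(\operatorname{Re}\operatorname{tr}\mathsf X+\tfrac12\|\mathsf X\|_{\rm HS}^2\big).$$
It follows from $|1+z|^2\le e^{2\operatorname{Re}z+|z|^2}$ and Schur's bound on the eigenvalues.

Here $\|\mathsf X\|_{\rm HS}^2\le C\|a\|_2^2\log r$ by (A.1). Also $\operatorname{tr}\mathsf X=\sum_ea(e)q_e+O(1+\|a\|_2^2)$, because $\|a\|_1/L\le C\|a\|_2$. Apply Proposition 2.2(ii) to $E=\det K_\theta^a$. ∎

### A.3. The variance of the first Fourier mode

**Lemma A.1.** *Let $\tau=\lambda_+(0,1)/\lambda_+(1,0)$, which is not real. Uniformly in $s\in\mathcal S\cap L^{-1}\mathbb Z^2$,*
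$$L^{-2}\pi(|Y|^2)=|\operatorname{Im}\tau|/\pi+o(1).$$

*Proof.* Tilt the weights by $e^{tY+t'\bar Y}$, and differentiate $\det K_\theta$ in $t$ and $t'$ at zero. The first derivatives vanish by translation invariance. Hence $\pm Z_n\pi(|Y|^2)$ is the coefficient of $e^{in\cdot\theta}$ in $\det K_\theta\sum_{k\in\mathbb K_\theta}\Psi(k)$, where
$$\Psi(k)=\operatorname{tr}\big[U(k)U(k+\zeta)\big]-\operatorname{tr}\big[\partial_2^2\hat K\,\hat K^{-1}\big](k),\qquad U=\partial_2\hat K\,\hat K^{-1},\quad\zeta=(2\pi/L,0).$$
By Proposition 2.2(ii), it suffices to show that $L^{-2}\sum_k\Psi(k)=|\operatorname{Im}\tau|/\pi+o(1)$ uniformly on $\mathcal R$.

Around each zero, write $k=\pm\kappa+z$ and cut out the rectangle $|\operatorname{Re}z_1|\le\varepsilon$, $|\operatorname{Re}z_2|\le\varepsilon^2$. Inside it,
$$\Psi(k)=\frac{\rm const}{\lambda_\pm(z)\lambda_\pm(z+\zeta)}+O(1/\delta(k)).$$
The main term telescopes along each row, leaving $O(L/\varepsilon)$, and there are $O(\varepsilon^2L)$ rows. So the two rectangles contribute $O(\varepsilon)$ to $L^{-2}\sum_k\Psi$.

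Outside the rectangles, $\Psi=-\partial_2(\partial_2P/P)+O_\varepsilon(1/L)$. The normalised sum thus tends to $(2\pi)^{-2}$ times the integral of $\partial_2P/P$ over the top sides of the rectangles, minus its integral over the bottom sides.

Near $\kappa$ we have $\partial_2P/P=\tau/(z_1+\tau z_2)+O(1)$. This zero therefore contributes $-2\pi i\tau\operatorname{sgn}(\operatorname{Im}\tau)+O(\varepsilon)$. The other zero contributes the same expression with $\bar\tau$ in place of $\tau$. The total is $4\pi|\operatorname{Im}\tau|+O(\varepsilon)$. Let $L\to\infty$ and then $\varepsilon\to0$. ∎
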